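\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{\rm\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\rm\bf Proposition}
\newtheorem{lemma}[theorem]{\rm\bf Lemma}
\newtheorem{corollary}[theorem]{\rm\bf Corollary}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\title[Buser's conjecture]{Short pants decompositions and Buser's conjecture for orientable and non-orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complete hyperbolic surface of finite area, orientable or not and with or without punctures, has a pants decomposition whose curves have length at most a universal constant times the square root of the area. This is Buser's conjecture, and it shows that Bers' constant in genus $g$ is of order exactly $\sqrt g$. The same bound holds for arbitrary Riemannian and triangulated surfaces, with a constant that does not depend on the topology.
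\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fenchel-Nielsen coordinates on Teichm\"uller space are attached to a pants decomposition, and as Papadopoulos and Penner \cite{PP} have shown, they are available whether or not the surface is orientable. To use them on moduli space, one must be able to choose on each hyperbolic surface a decomposition whose curves are short. Bers \cite{Bers} proved that this can be done with a bound depending only on the topology. The best such bound for closed orientable surfaces of genus $g$ is \emph{Bers' constant} $B_g$, and the purpose of this paper is to determine its order of growth.

We shall prove that a complete hyperbolic surface $X$ of finite area has a pants decomposition in which every curve has length at most $C\sqrt{|\chi(X)|}$, where $C$ is universal. The surface may have cusps and may be non-orientable, in which case some of the curves may be 1-sided. Curvature plays no role in the proof, and we shall obtain the bound $C\sqrt{\area}$ for every Riemannian metric on a closed surface.

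Buser showed that $B_g\geq\sqrt{6g}-2$ and conjectured that the square root is the true order of growth, see \cite[Chapter 5]{Buser}. Buser and Sepp\"al\"a \cite{BS} gave an upper bound linear in $g$, which Parlier \cite{Parlier23} has sharpened to $4\pi(g-1)$. Balacheff and Parlier \cite{BP} proved the conjecture for punctured spheres and for hyperelliptic surfaces. For Riemannian metrics, the known bound is of order $\sqrt{g\cdot\area}$, see \cite{Buser,BPS}, and Colin de Verdi\`ere, Hubard and de Mesmay \cite{CHM} obtained its analogue for triangulations. As for the sum of the lengths, Guth, Parlier and Young \cite{GPY} showed that it must sometimes be at least $g^{7/6-\varepsilon}$, and Parlier \cite{Parlier26} has recently shown that it can always be made $O((g\log g)^{3/2})$. To our knowledge, the published upper bounds for $B_g$ itself are all linear.

As in the classical arguments, we dismantle the surface by cutting along one arc after another. Each cut removes a pair of pants, and the problem is to keep every boundary curve short. Two ideas make this possible. The first is that in a surface of small radius, handles can be used to sort arcs. Consequently, if $t$ is a little smaller than the genus, then any $t$ pairs of boundary points can be joined by disjoint short arcs, and we may splice boundary curves together in any way we please a limited number of times. The second is that after the boundary curves have been spliced in random pairs, a great many bands can be removed two at a time without any curve growing. In genus $m$, this works with curves of length $m^{2/5}$ times the radius. The gain over $m^{1/2}$ absorbs all logarithmic losses when we pass from small scales to large ones, provided that these are logarithms of the complexity visible at the given scale and not of the total genus. An isoperimetric inequality enjoyed by a smallest counterexample allows us to arrange this.

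Several auxiliary tools are borrowed. Capping boundary curves and regularizing a surface by cutting off its thin parts go back to Gromov \cite{Gromov}, see also \cite{BPS}. The comparison of a minimizing cut with small spheres is in the spirit of Papasoglu \cite{Papasoglu}. We also use the ball growing of Awerbuch \cite{Awerbuch} and the randomly shifted Voronoi cells of Miller, Peng and Xu \cite{MPX,MPVX}.

The plan of the paper is the following. Section \ref{s:statements} fixes terminology and states the results, and section \ref{s:moves} introduces the moves by which a surface is dismantled. Sections \ref{s:arcs} and \ref{s:genus} develop the two ideas just described. Section \ref{s:regions} explains how to pass from one scale to the next, and section \ref{s:proof} completes the proof in the combinatorial setting. Section \ref{s:apps} collects some consequences and questions. The passage to Riemannian and hyperbolic metrics is made in appendix \ref{app}.

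\section{Background and Statements of Results}\label{s:statements}

Surfaces are not assumed to be orientable. As in \cite{PP}, a \emph{pants decomposition} of a compact surface $S$ is a family of disjoint simple closed curves, 1- or 2-sided and including the components of $\partial S$, which cuts $S$ into pairs of pants. For a surface with cusps, one first removes a neighborhood of each cusp.

\begin{theorem}[Buser's Conjecture]\label{thm:hyp}
There is a constant $C$ such that every connected complete hyperbolic surface $X$ of finite area, possibly non-orientable and possibly punctured, has a pants decomposition by geodesics of length at most $C\sqrt{|\chi(X)|}$.
\end{theorem}

Together with Buser's lower bound, this gives:

\begin{corollary}
For all $g\geq2$, we have $\sqrt{6g}-2\leq B_g\leq C\sqrt{2g-2}$.
\end{corollary}

\begin{theorem}[Riemannian Square Root Theorem]\label{thm:riem}
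There is a constant $C$ such that every compact connected Riemannian surface $S$ with $\chi(S)<0$ and with $k\geq0$ boundary components of lengths $l_1,\dots,l_k$ has a pants decomposition whose curves have length at most
$$C\,\bigl(\area(S)+l_1^2+\dots+l_k^2\bigr)^{1/2}.$$
\end{theorem}

Both theorems will follow from a combinatorial one. A \emph{ribbon graph} $G$ is a compact surface $S(G)$ built from disks (the vertices) and possibly twisted bands (the edges). A boundary component consists alternately of sides of bands and of \emph{corners} on vertices, and its \emph{perimeter} is the number of these sides. The \emph{Euler genus} $\gamma(G)$ of a connected ribbon graph is $2-\chi$ of the closed surface obtained by filling in its boundary, and it is extended additively to disconnected ones. Deleting an edge lowers $\gamma$ by at most $2$, and does not change it if the two sides of the edge lie on distinct boundary components. Distance and radius refer to the graph metric.

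The \emph{length} of a closed curve in $S(G)$, or of an arc with endpoints on vertices, is the least number of bands traversed by a homotopic one, endpoints being fixed. By the usual removal of bigons, disjoint simple curves and arcs can be isotoped so as to realize their lengths simultaneously.

It is convenient to relax the notion of a pants decomposition. A \emph{cutting system} is a finite family of disjoint simple closed curves, including the boundary, which cuts the surface into spheres with at most three holes. A cutting system remains one when boundary components are filled with disks. On a connected surface with $\chi<0$, it contains a pants decomposition: discard the null-homotopic curves, and then repeatedly discard one of two curves which cobound an annulus, always retaining boundary curves and 1-sided curves. Let $B(G)$ be the least $\ell$ such that $S(G)$ has a cutting system by curves of length at most $\ell$.

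\begin{theorem}[Combinatorial Square Root Theorem]\label{thm:comb}
There is a constant $C_0$ such that $B(G)\leq C_0\sqrt n$ whenever the ribbon graph $G$ has $n$ boundary components, each of perimeter three.
\end{theorem}

Throughout, $c$ and $C$ denote positive absolute constants which may change from line to line, and logarithms are taken to base $2$.

\section{Elementary Moves on Ribbon Graphs}\label{s:moves}

From now on, each boundary component of a ribbon graph is declared to be either a \emph{face} or a \emph{rim}. Rims mark the places where something else is attached and are never disturbed. We fix a number $\ell_*$, which will be $C_0\sqrt n$, and allow four moves.

\begin{enumerate}
\item[I.] Delete an edge which has faces on both sides.
\item[II.] Cut along a properly embedded arc with both endpoints on faces.
\item[III.] Cut along a 2-sided simple closed curve.
\item[IV.] Discard a component $H$ without rims such that $B(H)\leq\ell_*$.
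\end{enumerate}

The arcs and curves are required to meet each band in segments running from one end to the other. The result is then a ribbon graph which maps simplicially to the original one, and we declare its new boundary components to be faces. Each rim persists with all its sides and corners. We say that $G$ \emph{reduces to $G'$ below $\ell$} if some sequence of moves leads from $G$ to $G'$ and all faces that occur have perimeter at most $\ell$.

The moves are local in the following sense. Suppose that $Y'$ is a subgraph of $Y$, or is obtained from $Y$ by cutting it open along the core of a subtree $P$. Declare every boundary component of $Y'$ which is not a face of $Y$ to be a rim. Then any move on $Y'$ is also a move on $Y$. It changes neither the perimeters of the other faces of $Y$ nor, in the second case, the tree $P$.

\begin{lemma}\label{lem:moves}
If $G$ has no rims and reduces to the empty graph below $\ell_*$, then $B(G)\leq\ell_*$.
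\end{lemma}

\begin{proof}
We argue backwards along the sequence of moves, noting that lengths measured after a move bound those measured before it. There is nothing to check for moves III and IV. Moves I and II are cuts along an arc $\alpha$. A regular neighborhood of $\alpha$ together with the faces it meets is bounded by the old and the new faces, and it is either a pair of pants or a projective plane with two holes. In the latter case, $\alpha$ and part of the old face form a 1-sided curve which cuts it into a pair of pants. The length of this curve is at most the perimeter of the old face for move I, and of the new face for move II.
\end{proof}

To \emph{cap} a boundary component of perimeter $h\geq1$, attach to it a cylinder made of $h$ rows of $h$ squares, divide each square into two triangles, and close the cylinder by a cone of $h$ triangles. This replaces the component by at most $3h^2$ components of perimeter three.

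\begin{lemma}\label{lem:cap}
If $G'$ is obtained from $G$ by capping boundary components of perimeter at most $h$, then $B(G)\leq\max\{B(G'),h\}$.
\end{lemma}

\begin{proof}
Take an optimal cutting system of $S(G')$ which realizes its lengths, and fill in all the new triangles except for one in each cone. We obtain a cutting system of the union of $S(G)$ with some boundary annuli. A curve contained in such an annulus is trivial or peripheral. Any other curve meets the annulus in simple arcs, and each of them is homotopic to an embedded arc of the capped component, say of perimeter $h'$. If the arc visits the apex of the cone, then it traverses more than $h'$ bands, so this homotopy shortens it. If it does not, then projecting the cylinder to its base does not lengthen it.
\end{proof}

Let $\sigma$ be an arc of a face or rim which runs from one corner to another along $h$ sides of bands. To \emph{double} $\sigma$, we cut along the boundary of a thin disk lying just inside $\sigma$ and discard the disk. Afterwards $\sigma$ runs along a new path of $h$ edges whose interior vertices have valence two, and there is a new face of perimeter $2h$ between this path and the old one. The other perimeters and the Euler genus are unchanged.

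A \emph{$\rho$-bouquet} is a ribbon graph consisting of a tree $\tau$ of diameter at most $2\rho$ together with paths of at most $2\rho$ edges, called \emph{links}, which have their endpoints on $\tau$ and are otherwise disjoint from $\tau$ and from each other. To \emph{prune} it is to remove repeatedly any leaf of $\tau$ which is not an endpoint of a link. In a pruned bouquet, a face with $i\geq1$ sides along links has perimeter at most $4\rho i$.

\begin{lemma}\label{lem:normal}
Let $\rho$ be a positive integer, and let $G$ be a connected ribbon graph with at least one edge, of radius at most $\rho$, whose faces have perimeter at most $L$. Suppose that it has $\kappa$ rims of total perimeter $b$, and put $u=\kappa+b/\rho$. Then $G$ reduces below $20(L+\rho)$ to a pruned $\rho$-bouquet of the same Euler genus with at most $3\gamma(G)+6u$ links. At most $u$ of the links run along rims, and each face has at most $L/\rho+3$ sides along links.
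\end{lemma}

\begin{proof}
Let $\tau$ be a tree of shortest paths from a center to all the vertices, and regard the other edges as links. Divide each rim, and each face of perimeter greater than $2\rho$, into as few arcs of at most $\rho$ sides as possible, and double these arcs. The rims now run along at most $u$ links, and every face either has at most $L/\rho+1$ sides along links or has perimeter at most $2\rho$. While a face of the latter kind has more than three sides along links, double an arc of it which extends from the beginning of one such side to the end of the next. This lowers their number by one and creates a face with three sides along links.

Now prune. While a face with at most two sides along links shares a link with a different face, delete this link and prune again. The merged face has no more sides along links than the second face had. This gives the bounds on the faces.

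Suppose that $m\geq 1$ links and $f$ faces remain. A face with at most two sides along links is adjacent to a rim or is the only boundary component, so $f\leq 2m/3+u+1$. Euler's formula $m=f+\kappa+\gamma(G)-1$ then gives $m\leq3\gamma(G)+6u$.
\end{proof}

\section{Disjoint Arcs in a Surface of Small Radius}\label{s:arcs}

Orient the disk $S(\tau)$ of a bouquet. An arc with endpoints on this disk is \emph{even} if it carries the orientation at one endpoint to the orientation at the other, and \emph{odd} otherwise.

\begin{proposition}\label{prop:arcs}
There is a constant $C_1$ with the following property. Let $t\geq2$, and let $H$ be a $\rho$-bouquet with $m\geq C_1t\log^2t$ links and with $\gamma(H)\geq m/2$. Suppose given at most $t$ pairs of points of $\partial S(H)$, all distinct and lying on vertices of $\tau$, and, if $H$ is non-orientable, a parity for each pair. Then the pairs can be joined by disjoint arcs of the given parities and of length at most $C_1\rho\log^4m$, in such a way that cutting along these arcs leaves a connected ribbon graph of radius at most $C_1\rho\log^4m$.
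\end{proposition}

\begin{proof}
We first find many disjoint handles. Divide the disk $S(\tau)$ by disjoint chords in the pattern of a balanced binary tree whose leaves carry the ends of the links. This exhibits $S(H)$ as the surface of a ribbon graph $\Gamma$ with at most $4m$ vertices, of valence at most three and of radius $O(\log m)$. A path of $s$ edges in $\Gamma$ has length at most $4\rho(s+1)$ in $H$.

Call a subgraph of $\Gamma$ a \emph{handle} if it has $O(\log m)$ vertices and its surface is a M\"obius band or a one-holed torus. A connected subgraph of positive Euler genus and of radius $O(\log m)$ contains a handle. Indeed, relative to a tree of shortest paths there is either a twisted edge or a pair of interlaced edges, and we add to these the tree paths joining their ends. If $H$ is non-orientable, we thus begin by choosing a M\"obius band. Suppose that the handles chosen so far have at most $m/50$ vertices in all, and remove these vertices. By ball growing, we can delete at most $m/10$ further edges so that all components have radius $O(\log m)$: grow a ball until the edges leaving it number at most a small fixed fraction of those inside it, remove the ball, and repeat. The Euler genus is still at least $m/2-6m/50-m/5>0$, so there is another handle. In this way we obtain at least $cm/\log m$ disjoint handles.

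Shrink each handle to a thin neighborhood of its core. The closure of the complement is the surface of a connected ribbon graph of radius $O(\log^2m)$, because a path in $\Gamma$ can be diverted along the boundary circle of each handle that it meets. Thicken a tree of shortest paths in this graph to a disk $\Delta$. The given points lie on $\partial\Delta$, and after shrinking $\Delta$ slightly we may assume that it meets each handle in a single interval. The union of $\Delta$ and the handles is an embedded disk with bands attached, in which each passage through the disk or along a band has length $O(\rho\log^2m)$ in $H$. We orient $\Delta$. Since we shall be able to realize any parities when $H$ is non-orientable, we may as well measure them with respect to $\Delta$.

We next turn this subsurface into a network. Fix a large constant $h$. Let $\mathcal T$ be any rooted tree with at most three children at each node, and with no more nodes than $1/h$ times the number of handles. Assign $h$ consecutive handles around $\partial\Delta$ to each node in depth-first order, starting with the M\"obius band if there is one, and ignore any that are left over. Each subtree has a consecutive run of handles, which we cut off by a chord of $\Delta$. These chords can be taken disjoint, and they divide the subsurface into one piece for each node, adjacent according to $\mathcal T$. Each piece has one boundary circle and Euler genus at least $h$.

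In such a piece, any twenty pairs of disjoint boundary intervals can be joined by disjoint even strips. To see this, draw the strips in a disk, resolve each crossing by a handle, and add handles or cross caps until the surface is homeomorphic to the piece. If the piece is non-orientable, then one of the strips may be made odd by passing it through a cross cap. Since there are only finitely many topological patterns, each strip can be taken to traverse a bounded number of bands.

Now let $q\leq6t$ disjoint arcs, which we call \emph{wires}, start at prescribed points of $\partial\Delta\cap\partial S(H)$. A \emph{bundle} is a family of parallel wires ordered from left to right. Using a bounded number of even strips, a node can split incoming bundles into consecutive parts, concatenate the parts in any order, and send the results to its neighbors. Thus the wires can be collected into one bundle at the root: each node concatenates those starting on its at most four free boundary arcs with those received from its children. We claim that with a suitable $\mathcal T$, this bundle can then be put into any prescribed order.

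Suppose first that $q$ wires are labelled $0$ or $1$ and that we only want the zeros to precede the ones. A node splits the bundle into halves and sends them to two children, which solve the same problem recursively and send them back. The node then concatenates the two groups of zeros and the two groups of ones. This uses $O(q)$ nodes, and each wire visits $O(\log q)$ of them. To sort completely, a node has its first child move the wires destined for the first half to the front in this manner. It then has its other two children sort the two halves recursively, and concatenates the results. The resulting tree has $O(q\log q)$ nodes and depth $O(\log q)$, and each wire visits $O(\log^2q)$ nodes. There are enough handles for this if $C_1$ is large.

Finally, start a wire at each given point, and start two further wires, called \emph{guards}, immediately to its left and right. Denote the even pairs by $x_i,y_i$ and the odd ones by $x_i',y_i'$. Sort the wires into the order
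$$x_1\cdots x_a\;y_a\cdots y_1\;\;x'_1\cdots x'_{a'}\;y'_1\cdots y'_{a'}$$
followed by the guards. At the root, join the first two groups by an even strip and the next two by an odd strip, and lead the guards to a common point $o$. All the resulting arcs have length $O(\rho\log^4m)$. To reach $o$ from any vertex after cutting, follow a shortest path towards $o$ in $H$. If it meets a cut, follow that side of the cut to its end, and then follow the adjacent guard. This path also has length $O(\rho\log^4m)$.
\end{proof}

\section{Genus Reduction Theorem}\label{s:genus}

We first study the effect of cuts on the faces in a purely formal way. Consider a bouquet with $m$ links, and a set $\Lambda$ of links which have faces on both sides. Regard each face as a cyclic word. Its letters are the arcs of $\partial S(\tau)$ between consecutive ends of links, and each has \emph{weight} one. The sides of the links in $\Lambda$ are \emph{marks} standing between the letters. The total weight is at most $2m$.

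Deleting a link of $\Lambda$ reconnects the words at its two marks. We also allow a \emph{splice}: choose two places between letters and a direction of reading at each, break the words there, reconnect them crosswise respecting the directions, and insert a new letter of weight $\lambda\geq1$ at both junctions. If the bouquet is orientable, then the directions must be those of the boundary orientation. A splice is exactly what happens to the faces upon cutting along an arc of the appropriate parity. It can be used to split a face at any two places or to join two faces into one. At all times, any two sides of links on a face are separated by a letter.

\begin{lemma}\label{lem:words}
Let $\varepsilon=1/250$, let $m$ be sufficiently large, and suppose that $\lambda\leq m^{\varepsilon/2}$. There is a sequence of deletions and of at most $2m^{1-\varepsilon}$ splices after which at most $m^{1-\varepsilon}$ links of $\Lambda$ remain, and during which no face is heavier than both $80m^{2/5}$ and the heaviest initial face.
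\end{lemma}

\begin{proof}
Put $k=m^{2/5}$. The bound on the number of splices, as long as it holds, keeps the total weight below $3m$. We proceed in rounds.

A round begins by adjusting the weights. Whenever some face has weight greater than $3k$, split from it a face of weight between $k$ and $2k$. When there is no such face but some face of weight less than $k$ carries a mark, delete the corresponding link. The number of faces of weight at least $k$ never decreases, and it increases with each splice, so at most $3m/k$ splices are used. At the end, there are $N\leq3m/k$ faces carrying marks, and each has weight between $k$ and $3k$.

If at most $m^{1-\varepsilon}$ links of $\Lambda$ remain, we stop. Otherwise, we shall complete the round by deleting at least $cm^{1+2\varepsilon}/k$ links with at most $N$ further splices. There are then $O(km^{-2\varepsilon})$ rounds and $O(m^{1-2\varepsilon})$ splices in all, as required.

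Say that two remaining links of $\Lambda$ are in the same \emph{class} if they join the same two faces, which may coincide. Call a class \emph{large} if it has at least $m^{3\varepsilon}$ members.

\smallskip
Case 1.--- At least half of the remaining links lie in large classes. A face carries at most $3k$ marks, so we can greedily choose $m^{1-\varepsilon}/12k$ large classes no two of which involve a common face. Delete all their links. No face becomes heavier than $6k$.

\smallskip
Case 2.--- More than half lie in classes that are not large. At most $Nm^{3\varepsilon}$ of these links join a face to itself. Choosing one link from each of the other such classes, we obtain a simple graph on the $N$ faces with $E\geq m^{1-4\varepsilon}/4$ edges. Only the links of this graph will be used. Put $J=\lceil m^{10\varepsilon}\rceil$ and $\sigma=3k/J$, and fix a base point on each face.

Make the following independent random choices. Arrange the faces uniformly at random in ordered pairs $(A_i,B_i)$, leaving one out if $N$ is odd. Give each face a direction, namely the boundary orientation in the orientable case and a uniformly random one otherwise. Give each face an offset, uniform in $[0,6k]$. The \emph{time} of a place on a face is the offset plus the weight between the base point and that place, measured in the chosen direction on $A_i$ and in the opposite direction on $B_i$. Times lie in $[0,9k]$, and we divide this interval into $3J$ \emph{layers} of length $\sigma$. A given mark falls into any given layer with probability at most $1/2J$, with equality for the $J$ middle layers.

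A \emph{twin} is a pair of links $e,f$ such that, for some $i\neq l$, the link $e$ joins $A_i$ to $A_l$, the link $f$ joins $B_i$ to $B_l$, all four marks lie in the same layer, and the two sides of each link have opposite directions, as they do on an oriented surface. There are at least $E^2/2$ ordered pairs of links involving four distinct faces, and each is a twin with probability at least $c/(N^2J^3)$.

Say that two twins \emph{conflict} if they lie in the same layer and have an index in common. Condition on $e,f$ being a twin and on the choices made for its four faces. A conflicting twin with index $i$ consists of one of at most $\sigma+1$ links at $A_i$ and one of at most $\sigma+1$ links at $B_i$. As our graph is simple, these links must lead to two further faces. Those two faces must be paired, and both of the further marks must fall into the given layer. The expected number of conflicting twins is therefore at most
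$$C\frac{\sigma^2}{NJ^2}\leq C\frac{k^2}{NJ^4},\qquad\text{where}\quad \frac{k^2}{NJ^4}\geq\frac{m^{1/5}}{3J^4}\geq1 .$$
Every finite graph has an independent set of size at least $\sum_v1/(1+\deg v)$, see \cite{AS}. By Jensen's inequality, some outcome of our choices thus admits a conflict-free family of twins of size at least
$$c\,\frac{E^2}{N^2J^3}\cdot\frac{NJ^4}{k^2}=c\,\frac{E^2J}{Nk^2}\geq c\,\frac{m^{1+2\varepsilon}}{k}.$$

Fix this outcome. Splice each pair at its base points to form the cyclic word $A_iB_i$, along which time first increases and then decreases. Delete the twins of our family one after another in increasing order of their layers. The two faces involved in a twin $e,f$ read
$$p\;e\;q\;f\;s\qquad\text{and}\qquad p'\;\bar e\;q'\;\bar f\;s',$$
and deleting $e$ and $f$ turns them into $p\,q'\,s$ and $p'\,q\,s'$. Here $q$ consists of a final part of $A_i$, an inserted letter and an initial part of $B_i$, and it contains everything on $A_i$ and $B_i$ in the later layers. The same holds for $q'$ with the index $l$. So these subwords are merely exchanged, each face always contains exactly one of them, and the later twins are again of the displayed form.

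At every stage, a face consists of two inserted letters, a part along which time increases and a part along which it decreases, except that in each part the time may jump once in each layer, by at most $\sigma$. Its weight is thus at most $2(9k+3J\sigma)+2\lambda\leq37k$. Between the deletions of $e$ and $f$ there is one face of weight at most $74k$. This completes the round.
\end{proof}

\begin{theorem}[Genus Reduction]\label{thm:genus}
There are constants $\eta>0$, $C_2$ and $M_0$ with the following property. Let $G$, $\rho$, $L$ and $u$ be as in Lemma \ref{lem:normal}, and let $M\geq\max\{M_0,\gamma(G)\}$. Then $G$ reduces below $C_2(L+\rho M^{2/5})$ to a connected ribbon graph of radius at most $C_2\rho\log^4M$ and of Euler genus at most $u+\gamma(G)M^{-\eta}$.
\end{theorem}

\begin{proof}
Write $\gamma=\gamma(G)$. If $\gamma\leq u$, there is nothing to do. Otherwise, Lemma \ref{lem:normal} gives a pruned $\rho$-bouquet with $m$ links, where $\gamma\leq m\leq9\gamma$. If $m\leq M^{2/5}$, delete all links which do not run along a rim. At most $u$ links remain, and no perimeter exceeds $8\rho m$.

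Suppose then that $m>M^{2/5}$, so that $m$ is large. Put $t=\lfloor2m^{1-\varepsilon}\rfloor$ and $T=\lceil C_1t\log^2t\rceil$, and note that $T\leq\gamma$. If the bouquet is non-orientable, distinguish a twisted link. Choose a minimal set of links, containing the distinguished one if any, which together with $\tau$ forms a bouquet $H$ with $\gamma(H)\geq T$. By minimality, $\gamma(H)\leq T+1$, and no link other than the distinguished one lies between distinct boundary components of $H$. So $H$ has at most two boundary components and at most $T+2$ links.

Let $\Lambda$ consist of the links which neither belong to $H$ nor run along a rim, and apply Lemma \ref{lem:words} with $\lambda=C_1\log^4m$. This formal process does not depend on where the splicing arcs will run, so we may carry it out completely before choosing any of them. Its splices determine at most $t$ pairs of places with parities. These places can be represented by distinct points of $\partial S(H)$ on vertices of $\tau$, since a cut always leaves a little of the original boundary on either side of its endpoint. Proposition \ref{prop:arcs} provides disjoint arcs in $S(H)$ of length at most $\lambda\rho$ which join them.

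Now perform the deletions and the cuts along these arcs in the prescribed order, removing all edges of a link when it is deleted. The faces evolve as in the formal process, and the perimeter of each is at most $4\rho$ times its weight. The final graph consists of $H$, cut along the arcs, with some links attached. It is therefore connected, and its radius is as claimed. Since cutting does not increase the Euler genus, the latter is at most
$$u+T+2+m^{1-\varepsilon}\leq u+\gamma\, m^{-\varepsilon/2}\leq u+\gamma\, M^{-\varepsilon/5}.\qedhere$$
\end{proof}

\section{Subdivision of a Smallest Counterexample}\label{s:regions}

Let $C_0\geq1$ be a constant, to be specified in section \ref{s:proof}. No other constant will depend on it. Suppose that Theorem \ref{thm:comb} fails for $C_0$, and let $G$ be a counterexample with the smallest possible $n$. Then $G$ is connected. We regard all its boundary components as faces and put $\ell_*=C_0\sqrt n$.

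Call a ribbon graph \emph{admissible} if some of its faces, called \emph{triangles}, are identified with distinct faces of $G$, in such a way that any edge with triangles on both sides corresponds to an edge of $G$ between these faces. Its other faces are called \emph{holes}. For a set $X$ of vertices, let $\vol(X)$ be the number of corners at $X$, let $\beta(X)$ be the number of these which lie on holes or rims, and let $e(X)$ be the number of edges with exactly one end in $X$. Put
$$\Phi(X)=e(X)+\beta(X).$$

\begin{lemma}\label{lem:iso}
In an admissible graph, $\vol(X)\leq3n/2$ implies $\vol(X)\leq11\,\Phi(X)^2$.
\end{lemma}

\begin{proof}
Let $Z$ be a set of at most $n/2$ faces of $G$, and let $h$ be the number of edges having $Z$ on exactly one side. We claim that $|Z|\leq3h^2$. If not, cut along the boundary curves of $Z$, which have total length $h$, and cap them. The two sides then have at most $|Z|+3h^2<n$ and $n-|Z|+3h^2<n$ faces. By the minimality of $n$ and Lemma \ref{lem:cap}, we get $B(G)\leq\ell_*$, a contradiction.

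Now let $Z$ be the set of triangles with all their corners in $X$. At most $e(X)$ other triangles have a corner in $X$, and each of them has at most one side with both ends in $X$. Hence $h\leq\Phi(X)$ and $\vol(X)\leq3|Z|+2e(X)+\beta(X)\leq11\Phi(X)^2$.
\end{proof}

Enlarging a ball $X$ by one step increases its volume by at least $e(X)$. In $G$ itself, the square root of the volume therefore grows at a definite rate until the volume exceeds $3n/2$, which is half of the total. So $G$ has radius at most $C_3\sqrt n$ for an absolute constant $C_3\geq1$.

Fix a small absolute constant $\theta>0$ and then a large one $r_*$. Given an integer $r$ with $r_*\leq r\leq\sqrt n$, call a vertex \emph{thin} if the ball $X$ of radius $r$ about it satisfies $\vol(X)\leq\theta r^2$ and $\beta(X)\leq\theta r$, and \emph{fat} otherwise. A hole or rim passing through a thin vertex has perimeter at most $\theta r$.

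\begin{lemma}\label{lem:thin}
Let $U$ be a set of vertices in an admissible graph without isolated vertices, and let $p\in U$ be thin. Then some ball $X$ about $p$ of radius at most $r$ in the subgraph induced on $U$ satisfies
$$\Phi(U\setminus X)\leq\Phi(U)-\tfrac13\Phi(X)<\Phi(U)\qquad\text{and}\qquad\vol(X)\leq4\sqrt\theta\,r\,\Phi(X).$$
\end{lemma}

\begin{proof}
For any such ball, $1\leq\vol(X)\leq\min\{\theta r^2,11\Phi(X)^2\}$, which gives $\Phi(X)>0$ and the last inequality. If $a$ edges join $X$ to $U\setminus X$, then $\Phi(U\setminus X)=\Phi(U)-\Phi(X)+2a$, so it suffices to have $a\leq\Phi(X)/3$. If this failed for every radius, then each step would increase the volume by at least $c\sqrt{\vol(X)}$. The ball of radius $r$ would then have volume at least $cr^2$, which is impossible for small $\theta$.
\end{proof}

We now introduce the scales. Fix a sufficiently large absolute constant $j_0$, and for $j\geq j_0$ put
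$$r_j=C_3\sqrt n\;2^{\,j_0^3-j^3},\qquad K_j=r_j/r_{j+1}=2^{3j^2+3j+1}.$$
Observe that $K_{j+1}/K_j=2^{6j+6}$ and that $1\leq n/(r_jr_{j+1})\leq2^{2j^3}K_j$. We write $x\lesssim y$ if $x\leq j^{C}y$ for an absolute constant $C$.

For an admissible graph $Y$, let $A$ be the number of triangles, $b$ the total perimeter of the holes and rims, and $\kappa$ the number of rims. Put
$$u_j(Y)=\kappa+\frac b{r_j},\qquad w_j(Y)=1+u_j(Y)+\frac A{r_jr_{j+1}}.$$
We call $Y$ a \emph{region of level $j$} if it is connected, its radius and the perimeters of its holes are at most $r_j$, and $u_j(Y)\leq n/(r_jr_{j+1})$. In that case $w_j(Y)\leq3n/(r_jr_{j+1})$. The graph $G$ is a region of level $j_0$.

\begin{proposition}\label{prop:subdiv}
Let $Y$ be a region of level $j$ with at least one edge, let $w=w_j(Y)$, and suppose that $r=\lfloor r_{j+1}/j^4\rfloor$ is at least $r_*$. Then $Y$ reduces below $r_j$ to a graph in which, after cutting it open along a subtree, there are disjoint subgraphs $Y_i$ with the following properties.
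\begin{enumerate}
\item Each $Y_i$ is a region of level $j+1$, and $\sum_iw_{j+1}(Y_i)\leq2^{7j^2}w$.
\item If each $Y_i$ is reduced to a connected graph $Y_i^*$ of radius at most $r_j/4$, then $Y$ becomes a connected graph of radius at most $3r_j$ and of Euler genus at most $\sum_i\gamma(Y_i^*)+2^{7j^2}w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Note that $r\leq\sqrt n$ and $b\leq n/r_{j+1}\leq n/r$. The construction has three steps.

\smallskip
Step 1.--- \emph{The tree.} Choose a maximal set of fat vertices at mutual distances greater than $2r$. Their balls of radius $r$ are disjoint, so there are $O(A/r^2+b/r)$ of them. Add one vertex on each rim. In a tree of shortest paths from a center of $Y$, let $P$ be the subtree joining the center to these vertices. Its number of edges satisfies
\begin{equation}\label{eq:P}
|P|/r\lesssim K_j\bigl(\kappa+A/r^2+b/r\bigr)\lesssim K_j^2w .
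\end{equation}
Cut $Y$ open along $P$ to obtain an admissible graph $Y^\circ$ with one new rim $\Pi$, of perimeter $2|P|$.\footnote{If $P$ is a single vertex, we put $Y^\circ=Y$ and let $\Pi$ denote this vertex. There is then only one cell in Step 3, and the argument simplifies.} The volume of $Y^\circ$ is $3A+b+2|P|\leq2(3A+b)\leq8n$. Every vertex at distance more than $3r$ from $\Pi$ is thin. Every rim of $Y$ lies within distance $2r$ of $\Pi$, since either all its vertices are fat in $Y$ or its perimeter is at most $\theta r$.

\smallskip
Step 2.--- \emph{Removing what is far from the tree.} For some radius between $3r$ and $4r$, the set $U_0$ of vertices within that distance of $\Pi$ has $e(U_0)\leq\vol(Y^\circ)/r$. Among all vertex sets containing $U_0$, let $U$ minimize $\Phi$. Since $\beta(U)\geq\beta(U_0)$, we have
\begin{equation}\label{eq:U}
e(U)\leq e(U_0)\leq\vol(Y^\circ)/r\leq8n/r.
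\end{equation}
Let $W$ be the subgraph induced on $U$. Each vertex of $W$ is within distance $r$ of $U_0$ in $W$, for otherwise the ball provided by Lemma \ref{lem:thin} could be removed from $U$. So $W$ is connected, and all its vertices lie within distance $5r$ of $\Pi$ in $W$.

We claim that each boundary component of $W$ which is not one of $Y^\circ$ has perimeter at most $6\theta r$. Such a component passes the end of an edge leading to a vertex $p\notin U$, and $p$ is thin. Some ball $X$ about $p$ in $Y^\circ$, of radius between $r/2$ and $r$, has $e(X)\leq4\theta r$. As $\Phi(U\cup X)\geq\Phi(U)$ and $\beta(X)\leq\theta r$, at most $5\theta r$ edges join $U$ to $X\setminus U$. Each side of our component lies either on a hole or on a triangle with a corner outside $U$. Among its sides within distance $r/4$ of $p$, there are thus at most $\theta r$ of the first kind and at most $5\theta r$ of the second. It must therefore close up after at most $6\theta r$ sides, as claimed.

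Cut along all these components. This separates a copy of $W$, in which they become holes, from a ribbon graph $W'$ without rims. The faces of $W'$ are the triangles and holes with a corner outside $U$, together with the cut curves. Those which are not triangles have perimeter at most $6\theta r$ each, and total perimeter at most $2b+e(U)\leq10n/r$.

To count the triangles of $W'$, apply Lemma \ref{lem:thin} repeatedly to the complement $U^c$, all of whose vertices are thin, until it is exhausted. The values of $\Phi$ on the removed balls add up to at most $3\Phi(U^c)\leq3(e(U)+b)\leq27n/r$, whence $\vol(U^c)\leq108\sqrt\theta\,n$. Capping the faces of $W'$ which are not triangles thus produces at most $(108\sqrt\theta+180\,\theta)n<n$ faces in all. By the minimality of $n$ and Lemma \ref{lem:cap}, we have $B(W')\leq\ell_*$, and we discard $W'$.

By \eqref{eq:P} and \eqref{eq:U}, the total perimeter $b_W\leq b+2|P|+e(U)$ of the holes and rims of $W$ satisfies $b_W/r\lesssim K_j^2w$.

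\smallskip
Step 3.--- \emph{The cells.} Choose at most $2|P|/r+1=2^{O(j^3)}$ vertices on $\Pi$, called \emph{sites}, so that every vertex of $W$ is within distance $6r$ of a site. Following \cite{MPX}, give each site $s$ an independent exponential random variable $\xi_s$ of mean $r$, and assign each vertex $v$ to the site which maximizes $\xi_s-d(s,v)$, distances being measured in $W$. A \emph{cell} is the subgraph induced on the vertices assigned to one site. If $v$ is assigned to $s$, then so is every vertex on a shortest path from $v$ to $s$. Each nonempty cell is therefore connected, contains its site, and has radius at most $6r+\max\xi_s$. With probability at least $9/10$, this is $O(j^3r)$ and hence at most $r_{j+1}$.

If a neighbor of $v$ is assigned to $s$, then $\xi_s-d(s,v)$ is within $2$ of the maximum at $v$. Condition on which sites give the $a$ largest values at $v$ and on the next largest value. By the memorylessness of the exponential law, the $a$ excesses over this value are independent, and each is at most $2$ with probability at most $2/r$, cf.\ \cite{MPVX}. Thus a given edge is \emph{mixed}, meaning that its ends lie in different cells, with probability at most $2/r$. Likewise, a given triangle meets three cells with probability at most $4/r^2$.

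Call such a triangle, or a side of a mixed edge lying on a hole or rim, a \emph{singularity}. By Markov's inequality, we may fix the $\xi_s$ so that the cells have radius at most $r_{j+1}$ and so that the numbers $\mu$ of mixed edges and $\nu$ of singularities satisfy
$$\mu/r+\nu\leq C\bigl(A/r^2+b_W/r\bigr)\lesssim K_j^2w .$$

A triangle meeting exactly two cells has two mixed sides. These triangles therefore form strips, which either end at singularities or are closed. A boundary component of a cell is a boundary component of $W$, or is one of the two sides of a closed strip, or passes a singularity, and there are at most $3\nu$ of the last kind. Cut along each side of a closed strip which has perimeter at most $r$, thus making it a face of the cell. A closed strip which is cut along both sides becomes a component with at most $4r$ edges, and we remove it by moves I and IV.

Let the $Y_i$ be the cells. The holes of $Y_i$ are the faces just created and those holes of $W$ of perimeter at most $r$ which lie entirely in $Y_i$. Its remaining boundary components, other than triangles, are declared to be rims. The holes and rims of all the cells have total perimeter at most $b_W+\mu$. The number $\kappa'$ of all their rims is at most $\kappa+1+3\nu+(b_W+\mu)/r$. Hence
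$$\sum_iu_{j+1}(Y_i)\lesssim K_j^2w\leq\frac{3K_j}{K_{j+1}}\cdot\frac n{r_{j+1}r_{j+2}} .$$
Since $K_{j+1}/K_j$ is exponential in $j$, each $Y_i$ is a region of level $j+1$ once $j_0$ is large. Each cell has a rim, passing through the corner of $\Pi$ at its site, so there are at most $\kappa'$ cells. Moreover $A/(r_{j+1}r_{j+2})\leq K_jK_{j+1}w$, and (1) follows.

For (2), recall that rims persist under moves. Each $Y_i^*$ thus still touches $P$, and all its vertices are within distance $r_j/2$ of $P$. Any other vertex lies on the cut side of a closed strip whose other side is a rim of some $Y_i$, and so is within distance $r+1$ of $Y_i^*$. This gives the connectedness and the bound on the radius.

Cutting open along the tree $P$ does not affect the Euler genus. Neither does deleting the mixed edges between consecutive triangles of the strips, provided that we spare one edge in each closed strip, because each of these deletions merges two distinct faces. At most $3\nu+\kappa'$ mixed edges are then left, and deleting them as well leaves the $Y_i^*$ together with some circles of Euler genus zero. The Euler genus was therefore at most $\sum_i\gamma(Y_i^*)+6\nu+2\kappa'$, which proves (2).
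\end{proof}

\section{Combinatorial Square Root Theorem}\label{s:proof}

We keep the notation of the previous section and put
$$\ell_j=C_3\sqrt n\;2^{\,j_0^3-j^3/10}.$$

\begin{proposition}\label{prop:induction}
If $j\geq j_0$ and $r_j\geq1$, then every region $Y$ of level $j$ reduces below $\ell_j$ to a connected ribbon graph of radius at most $j^{13}r_j$ and of Euler genus at most $2w_j(Y)$.
\end{proposition}

\begin{proof}
We use downward induction on $j$, which is legitimate because $r_j\geq1$ for only finitely many $j$. We may assume that $Y$ has an edge. Write $w=w_j(Y)$ and $L=\max\{\ell_{j+1},3r_j\}$. We claim that $Y$ reduces below $L$ to a connected graph $\hat Y$ of radius at most $3r_j$ with $\gamma(\hat Y)\leq2^{8j^2}w$.

If $\lfloor r_{j+1}/j^4\rfloor<r_*$, then $r_jr_{j+1}\leq2^{4j^2}$. We may take $\hat Y=Y$, since $\gamma(Y)$ is at most the number of edges, and this is at most $3A+b\leq2^{8j^2}w$. Otherwise, apply Proposition \ref{prop:subdiv} and then the inductive hypothesis to each $Y_i$. This is allowed by the locality of the moves, and we have $(j+1)^{13}r_{j+1}\leq r_j/4$. The result has Euler genus at most $3\cdot2^{7j^2}w$, which proves the claim.

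Now put $\rho=\lceil3r_j\rceil$ and $M=2^{21j^3/10}$. Since $w\leq3\cdot2^{2j^3}K_j$, we have $\gamma(\hat Y)\leq M$. The graph $\hat Y$ has the same rims as $Y$, so Theorem \ref{thm:genus} reduces it to a connected graph of Euler genus at most
$$u_j(Y)+2^{8j^2}M^{-\eta}\,w\leq2w$$
and of radius at most $C_2\rho\log^4M\leq j^{13}r_j$. The perimeters which occur are at most
$$C_2\bigl(L+\rho M^{2/5}\bigr)\leq C\bigl(2^{-3j^2/10}+2^{-3j^3/50}\bigr)\,\ell_j\leq\ell_j .$$
All of these inequalities hold for every $j\geq j_0$ once the absolute constant $j_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comb}]
Apply Proposition \ref{prop:induction} to $G$ at level $j_0$. As $j_0$ is an absolute constant, $G$ reduces below $O(\sqrt n)$ to a connected graph without rims, of radius $O(\sqrt n)$ and of Euler genus at most $2+2K_{j_0}=O(1)$. By Lemma \ref{lem:normal}, this reduces further to a pruned $O(\sqrt n)$-bouquet with $O(1)$ links. Such a bouquet has $O(\sqrt n)$ edges. We delete them all and discard the vertices.

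Thus $G$ reduces to the empty graph below $C_4\sqrt n$, where $C_4$ is an absolute constant that does not depend on $C_0$. If $C_0\geq C_4$, then Lemma \ref{lem:moves} gives $B(G)\leq C_0\sqrt n$, contrary to the choice of $G$.
\end{proof}

\section{Applications and Perspectives}\label{s:apps}

Theorem \ref{thm:hyp} says that every point of moduli space has Fenchel-Nielsen coordinates, in the sense of \cite{PP} for a suitable pants decomposition, whose length and twist parameters are all $O(\sqrt{|\chi|})$. Summing over the curves, it also gives a pants decomposition of total length $O(g^{3/2})$ on every closed hyperbolic surface of genus $g$, which removes the logarithmic factor from the bound in \cite{Parlier26}. Likewise, Theorem \ref{thm:comb} gives total length $O(g\sqrt n)$ on a closed surface of genus $g$ with $n$ triangles, in place of the bound $O(g^{3/2}\sqrt n)$ of \cite{CHM}.

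Our constants are effective but enormous, and it would be interesting to know whether $B_g/\sqrt g$ has a limit. The exponent $2/5$ in Theorem \ref{thm:genus} suggests that the square root is forced only by surfaces which, like Buser's examples, look flat at a large scale. One may also ask for the order of the longest curve in an optimal decomposition of a random surface.

\appendix

\section{Riemannian metrics and punctured surfaces}\label{app}

\begin{proof}[Proof of Theorem \ref{thm:riem}]
For all sufficiently small $\delta>0$, the surface $S$ has a triangulation with edges of length at most $\delta$, with at most $C\area(S)/\delta^2$ triangles, and with at most $Cl_i/\delta$ edges on the $i$-th boundary component. To obtain one, fix a triangulation whose triangles are $2$-bi-Lipschitz images of Euclidean ones, and subdivide it using fine square grids in these Euclidean triangles. The irregular pieces along the original edges number only $O(1/\delta)$.

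Let $G$ be the thickened 1-skeleton, and cap those boundary components of $G$ which correspond to $\partial S$. The resulting graph has $n\leq C(\area(S)+\sum_il_i^2)/\delta^2$ boundary components, each of perimeter three. By Theorem \ref{thm:comb} and Lemma \ref{lem:cap}, we have $B(G)\leq C\sqrt n$. Realize a corresponding cutting system in a very thin neighborhood of the 1-skeleton, and fill in the triangles. This gives a cutting system of $S$ by curves of Riemannian length at most $C\delta\sqrt n$, and it contains the desired pants decomposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Remove from $X$ disjoint neighborhoods of the cusps, bounded by horocycles of total length at most one. What remains is compact and has area at most $2\pi|\chi(X)|$, so Theorem \ref{thm:riem} gives a pants decomposition by curves of length at most $C\sqrt{|\chi(X)|}$. Replace each non-peripheral curve by its geodesic representative. These geodesics are simple and disjoint, cf.\ \cite{PP}, and they are no longer than the original curves.
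\end{proof}

\end{document}
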